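\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}
\usepackage[shortlabels]{enumitem}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\chz}{c_{\mathrm{HZ}}}

\title{High-degree holomorphic curves and a symplectic Minkowski theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\T$ be a four-torus with a linear symplectic form, of volume $V$. We prove that every simply connected open subset of $\T$ has Hofer--Zehnder capacity at most $2\sqrt V$. Volume is therefore not the only obstruction to embedding a star-shaped domain in a torus. The same theorem gives Minkowski's lattice point theorem in $\R^4$ with capacity in place of volume.

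When the symplectic form is integral, we prove the bound $V+1$ for every open set that does not carry all of $H_1(\T;\Q)$. This is optimal up to an additive error of $1$. We also give a uniform bound for subsets of disk cotangent bundles of higher genus surfaces, under a similar homological condition, and we find exact domains of small volume that embed in some tori of volume one but not in the standard one. Finiteness of the capacity of the whole torus is not proved. We reduce it to energy levels that carry all of the first homology.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background and statement of main results}

A function $H$ on a symplectic manifold $(M,\omega)$ generates the vector field $X_H$ with $\omega(X_H,-)=-dH$. The \emph{Hofer--Zehnder capacity} $\chz(M)$ is the supremum of $\max H$ over all compactly supported $H\geq0$ that attain their maximum on an open set and have no nonconstant closed orbit of period at most $1$ \cite{HZ94}.

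Upper bounds for $\chz$ usually come from holomorphic curves through a point \cite{HV92,Lu06}. Little is known where no such curves are counted. Zehnder \cite{Zeh87} found linear symplectic forms on the four-torus with infinite capacity, and Usher \cite{Ush12} found many more closed examples. For the standard torus, finiteness is a long-standing problem. It is also open for the disk cotangent bundle of a closed orientable surface of genus at least two; see Bimmermann's section of \cite{Open26}.

The same shortage of curves makes tori flexible targets for symplectic embeddings. Latschev--McDuff--Schlenk \cite{LMS13} showed that every linear four-torus is fully filled by a ball. Entov--Verbitsky \cite{EV16,EV18} showed that volume is the only obstruction to packing a torus by balls or ellipsoids. We know of no earlier obstruction, other than volume, to embedding a contractible domain in a torus.

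The two subjects meet in the following question. It is not trivial, because star-shaped domains can have large capacity and tiny volume \cite{ABHS18}.

\begin{question}
Does every star-shaped domain of small enough volume embed in the standard four-torus? Or is the Hofer--Zehnder capacity bounded on simply connected subsets of the torus?
\end{question}

The first alternative would make the capacity of the torus infinite. We prove that the second one holds, in every linear four-torus.

Throughout, $\T=\R^4/\Lambda$, where $\Lambda$ is a lattice and $\R^4$ has its standard form $\omega$. We write $V=\frac12\int_\T\omega^2$ for the covolume of $\Lambda$. We call $\T$ \emph{integral} if $\omega(\Lambda,\Lambda)\subseteq\Z$. The standard torus $\R^4/\Z^4$ is integral, with $V=1$. We write $T^2(a)$, $S^2(a)$ and $D(a)$ for the torus, sphere and open disk of area $a$.

The \emph{rank} of a connected submanifold $U\subseteq\T$ is the dimension of the image of $H_1(U;\Q)\to H_1(\T;\Q)$. The rank of a disconnected one is the largest rank of a component.

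\subsubsection{A Minkowski theorem for capacity}

\begin{thm}\label{thm:one}
Every open set $U\subset\T$ of rank at most $1$ satisfies $\chz(U)\leq2\sqrt V$.
\end{thm}

The optimal constant lies between $\sqrt2$ and $2$, by \cite{LMS13}. The hypothesis on the rank cannot be relaxed. Indeed, $T^2(1/A)\times D(A)$ has capacity at least $A$, and it is a set of rank $2$ in a torus of volume $1$.

Blichfeldt's form of Minkowski's theorem says that a set of volume greater than $V$ contains two distinct points that differ by a lattice vector. Theorem~\ref{thm:one} gives the same conclusion for sets that may have arbitrarily small volume.

\begin{cor}\label{cor:mink}
If $U\subset\R^4$ is open and $\chz(U)>2\sqrt V$, then $U$ contains two distinct points that differ by an element of $\Lambda$.
\end{cor}

\begin{cor}\label{cor:star}
For every $\epsilon>0$ there is a smooth star-shaped domain in $\R^4$, of volume less than $\epsilon$, that embeds symplectically in no linear four-torus of volume $1$.
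\end{cor}

\subsubsection{The capacity of integral tori}

When the form is integral, we can allow every rank but the largest.

\begin{thm}\label{thm:two}
If $\T$ is integral, then every open set $U\subset\T$ of rank at most $3$ satisfies $\chz(U)\leq V+1$.
\end{thm}

The subset $T^2(1)\times D(V)$ of $T^2(1)\times T^2(V)$ shows that the bound cannot be lowered below $V$. Integrality cannot be dropped, since Zehnder's examples contain open sets of rank $3$ with infinite capacity.

A relatively compact subset of such a $U$ lifts to a compact part of a cover, so its capacity was known to be finite \cite{HV92}. That argument gives a bound that grows with the size of the lift. What is new is that the bound does not depend on $U$.

Our next result applies to every Hamiltonian on the torus. For a regular value $s$ of $H$, let $\tau(s)\in(0,\infty]$ be the infimum of the periods of the closed orbits in $H^{-1}(s)$.

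\begin{thm}\label{thm:three}
Let $\T$ be integral and let $H:\T\to\R$ be smooth. Let $G\subset(\min H,\max H)$ be the set of regular values $s$ for which $H^{-1}(s)$ has rank at most $3$. Then
\[\int_G\tau(s)\,ds\leq2(V+1).\]
\end{thm}

For example, let $H$ be a function on the standard torus such that each component of each regular level has first Betti number at most $3$. If $\max H-\min H>4$, then $H$ has a nonconstant closed orbit of period less than $1$.

\begin{cor}\label{cor:cot}
Let $D^*\Sigma$ be the open unit disk cotangent bundle of a closed orientable Riemannian surface of genus at least two. There is a constant $C$ with the following property. If $U\subset D^*\Sigma$ is open and connected, and the image of $H_1(U;\Q)$ in $H_1(\Sigma;\Q)$ has dimension at most $3$, then $\chz(U)\leq C$.
\end{cor}

\subsubsection{Embeddings that detect the cohomology class}

Let $P(\epsilon,A)$ be the product of $T^2(\epsilon)\setminus\{\mathrm{pt}\}$ with $D(A)$. It has volume $\epsilon A$. Its second cohomology vanishes, so the periods of $\omega$ give no obvious obstruction to embedding it.

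\begin{thm}\label{thm:four}
Let $V$ be a positive integer, let $A>V+1$, and let $\epsilon>0$. Then some relatively compact open subset of $P(\epsilon,A)$ embeds symplectically in no integral torus of volume $V$.
\end{thm}

For $A\leq V$ and $\epsilon\leq1$, the manifold $P(\epsilon,A)$ does embed in $T^2(1)\times T^2(V)$. Also, whenever $\epsilon A\leq V$, it embeds in the torus $T^2(\epsilon)\times T^2(V/\epsilon)$, which has volume $V$. Entov--Verbitsky \cite{EV16} used Ratner's theorem to transfer embeddings of domains with $H^2=0$ between irrational tori of equal volume. Theorem~\ref{thm:four} shows that there is no such transfer to the standard torus.

\subsection{Comments on the proofs}

\subsubsection{Many points, little area}

The main idea is taken from Prasad \cite{Pra24}. In a rational or ruled surface, a holomorphic curve whose area is of order $d$ can be made to pass through about $d^2$ points. Prasad spreads these points along a long neck around an energy level, and finds by pigeonhole that most of them lie on pieces of the curve with small action.

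We spread the points over the sheets of a covering space instead. The torus has no curves to count, but large boxes in its covers embed in ruled surfaces. A box of volume $R^4$ contains about $R^4/V$ disjoint lifts of a given relatively compact set. One closed curve, of area about $2R^4/\sqrt V$, passes through a chosen point in every lift. Some lift therefore receives area at most about $2\sqrt V$.

The lifts may be very long. Their length matters only near the boundary of the box, and this effect vanishes as $R\to\infty$. That is why the final bound is uniform.

\subsubsection{From curves to closed orbits}

We then use the adiabatic neck stretching of Fish--Hofer \cite{FH22}, also used in \cite{Pra24}, which stretches along many energy levels at once. We need only one consequence: a curve that crosses a range of levels has area at least $\int\tau(s)\,ds$, up to a small error. We prove this directly from the coarea formula, with no compactness theorem for curves.

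\subsubsection{Comparisons to other works}

Bangert \cite{Ban98} worked in the universal cover of an almost complex torus to construct an entire holomorphic curve. The counting of lifts goes back to Blichfeldt. For Liouville domains, an inequality for many disjoint copies in a ball is contained in the monotonicity and disjoint union properties of Hutchings' ECH capacities \cite{Hut11}. Combined with our counting of lifts, these properties give another proof of Corollary~\ref{cor:star}.

\subsection{Remarks and questions}

\subsubsection{What is not proved}

We do not prove that $\chz(\R^4/\Z^4)$ or $\chz(D^*\Sigma)$ is finite. A set of rank $4$ has no compact lift to an infinite cover, so our argument does not apply to it. Bounds from ECH capacities are not available for all of $D^*\Sigma$ either, since Beiner \cite{Bei25} showed that they are infinite there; see \cite{Bei26} for closed manifolds. By Theorem~\ref{th:period} below, the open problem for the torus concerns only the range of energies in which both a sublevel set and a superlevel set have rank $4$.

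\subsubsection{Higher dimensions}

The proof needs curves whose area grows like the square root of the number of point constraints. We have these only in dimension four, and we do not know whether Corollary~\ref{cor:mink} has an analogue in $\R^6$.

\subsection{Outline of article}

The area bound for stretched curves is proved in \S\ref{sec:prelim}. In \S\ref{sec:cap} we construct curves of small area and prove Theorems~\ref{thm:one}--\ref{thm:three} and their corollaries. Theorem~\ref{thm:four} is proved in \S\ref{sec:punct}. Appendix~\ref{sec:app} records the existence result for closed curves.

\section{Preliminaries}\label{sec:prelim}

In this section $(M,\omega)$ is a symplectic $4$-manifold and $H$ is a smooth proper map from $M$ to an interval. Fix a compact set $S$ of regular values, and put $K=H^{-1}(S)$. The function $\tau$ is defined as in the introduction. The \emph{area} of a holomorphic map $u:C\to M$ is $\int_Cu^*\omega$.

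\subsection{Stretched almost-complex structures}\label{sub:stretch}

Near $K$, choose a $1$-form $\lambda$ with $\lambda(X_H)=1$, and define $Z$ by $\omega(Z,-)=\lambda$. Then $dH(Z)=\omega(Z,X_H)=1$ and $\lambda(Z)=0$. The plane field $\xi=\ker dH\cap\ker\lambda$ is the $\omega$-orthogonal complement of the span of $Z$ and $X_H$. Choose a compatible complex structure $j$ on $\xi$, and write $|e|^2=\omega(e,je)$ for $e\in\xi$.

For $L>0$, define $J_L$ near $K$ by
\begin{equation}\label{eq:JL}
J_LZ=LX_H,\qquad J_LX_H=-L^{-1}Z,\qquad J_L|_\xi=j.
\end{equation}
It is $\omega$-compatible. Compatible structures form a bundle with contractible fibers, so some compatible structure on $M$ agrees with $J_L$ along $K$.

\subsection{Approximate orbits}

An \emph{approximate orbit} at level $s\in S$ is a smooth loop $\gamma:\R/P\Z\to H^{-1}(s)$, with $P>0$, such that $\lambda(\dot\gamma)=1$. Thus $\dot\gamma=X_H+e$ with $e\in\xi$. We call $P$ its \emph{period} and $E=\int_0^P|e|^2\,dt$ its \emph{error}.

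\begin{lem}\label{lem:approx}
Let $\gamma_n$ be approximate orbits at levels $s_n\to s$, with periods $P_n\to P<\infty$ and errors $E_n\to0$. Then $P>0$ and $\tau(s)\leq P$.
\end{lem}

\begin{proof}
The proof has two steps. Constants are independent of $n$.

\noindent\textbf{Step 1:} We show that $P>0$. In a fixed Riemannian metric, the length of $\gamma_n$ satisfies $\ell_n\leq C(P_n+\sqrt{P_nE_n})$. Suppose that $P=0$. Then $\ell_n\to0$, so a subsequence of the loops lies in a single coordinate ball. In these coordinates, subtract from $\lambda$ the constant form that equals $\lambda$ at $\gamma_n(0)$. This does not change its integral over $\gamma_n$, and the difference has norm at most $C\ell_n$ along the loop. Hence
\[P_n=\int_{\gamma_n}\lambda\leq C\ell_n^2\leq C'(P_n^2+P_nE_n).\]
Dividing by $P_n$ gives $1\leq C'(P_n+E_n)$, which fails for large $n$.

\noindent\textbf{Step 2:} Regard the $\gamma_n$ as maps $\R\to K$. By Step 1 and the Cauchy--Schwarz inequality, they are equicontinuous, and $\int|e_n|\to0$ on each bounded interval. A subsequence converges locally uniformly to a $P$-periodic map $\gamma:\R\to H^{-1}(s)$. Passing to the limit in the integrated form of $\dot\gamma_n=X_H+e_n$ shows that $\gamma$ is an orbit of $X_H$. Thus $\tau(s)\leq P$.
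\end{proof}

Applied to genuine orbits, the lemma shows that $\tau$ is positive and lower semicontinuous on $S$. It is therefore an increasing limit of continuous functions $f$ with $0<f<\tau$. By monotone convergence,
\begin{equation}\label{eq:sup}
\int_S\tau=\sup\Big\{\int_Sf\ :\ f\text{ is continuous on }S,\ 0<f<\tau\Big\}.
\end{equation}

\subsection{The area of a crossing curve}

\begin{prop}\label{prop:cross}
Let $f:S\to\R$ be continuous, with $0<f<\tau$. The following holds for all sufficiently large $L$. Let $J$ be a compatible structure on $M$ that equals $J_L$ along $K$. Let $u:C\to M$ be a $J$-holomorphic map from a Riemann surface without boundary. Suppose that $(H\circ u)^{-1}(s)$ contains a nonempty compact relatively open subset for each $s\in S$. Then
\[\int_Cu^*\omega\geq\int_Sf(s)\,ds.\]
\end{prop}

\begin{proof}
The proof has two steps.

\noindent\textbf{Step 1:} For large $L$, every approximate orbit at a level $s\in S$ satisfies
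\begin{equation}\label{eq:cost}
P+LE\geq f(s).
\end{equation}
If not, there are $L_n\to\infty$ and approximate orbits with $P_n+L_nE_n<f(s_n)$. Then $E_n\to0$, and we may assume that $s_n\to s$ and $P_n\to P\leq f(s)$. Lemma~\ref{lem:approx} gives $\tau(s)\leq f(s)$, a contradiction.

\noindent\textbf{Step 2:} Put $h=H\circ u$. Consider a point of $h^{-1}(S)$ where $dh\neq0$. Let $w\neq0$ be tangent to the level of $h$, and put $v=du(w)$. Since $dH(v)=0$, we have $v=\lambda(v)X_H+e$ with $e\in\xi$. By \eqref{eq:JL},
\[dh(iw)=dH(Jv)=-\lambda(v)/L.\]
Thus $\lambda(v)\neq0$, and we scale $w$ so that $\lambda(v)=1$. Then
\[u^*\omega(w,iw)=\omega(v,Jv)=L^{-1}+|e|^2,\qquad (dh\wedge u^*\lambda)(w,iw)=L^{-1}.\]
It follows that
\begin{equation}\label{eq:area}
u^*\omega=(1+L|e|^2)\,dh\wedge u^*\lambda.
\end{equation}

By Sard's theorem, almost every $s\in S$ is a regular value of $h$. For such $s$, the hypothesis provides a circle in $h^{-1}(s)$. Its image, parametrized so that $\lambda(\dot\gamma)=1$, is an approximate orbit. The integral of $(1+L|e|^2)u^*\lambda$ over the circle is $P+LE$, which is at least $f(s)$ by \eqref{eq:cost}. The form $u^*\omega$ is nonnegative everywhere on $C$. Integrating \eqref{eq:area} over $h^{-1}(S)\cap\{dh\neq0\}$ and applying Fubini's theorem proves the proposition.
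\end{proof}

\section{Bounds for the capacity}\label{sec:cap}

\subsection{An existence result for curves of small area}

Let $U\subset\T$ be open and connected. We say that $U$ is \emph{thin, with constant $c$}, in each of the following cases:
\begin{enumerate}[(a)]
\item $U$ has rank at most $1$, and $c=2\sqrt V$;
\item $\T$ is integral, $U$ has rank at most $3$, and $c=V+1$.
\end{enumerate}

\begin{prop}\label{prop:small}
Let $U$ be thin with constant $c$, and let $\Omega$ be an open set whose closure lies in $U$. Fix a point $p\in\Omega$, a compatible almost-complex structure $J$ on $\T$, and $\delta>0$. Then there is a proper $J$-holomorphic map $u:C\to\Omega$, defined on a possibly disconnected Riemann surface without boundary and nonconstant on each component, such that:
\begin{enumerate}[(i)]
\item $\int_Cu^*\omega\leq c+\delta$;
\item $p\in u(C)$, and the connected component of $u(C)$ containing $p$ is not compact.
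\end{enumerate}
\end{prop}

The proof is given in \S\ref{sub:proof}. We first derive the main results from it.

\subsection{Proofs of Theorems \ref{thm:one} and \ref{thm:two}}

Both follow from the next statement. Given $H:\T\to\R$ and $p\in\T$, let $U_s$ denote the component of $\{H>s\}$ that contains $p$, for $s<H(p)$.

\begin{thm}\label{th:period}
Suppose that $U_{s_0}$ is thin with constant $c$. Then $\int_{s_0}^{H(p)}\tau(s)\,ds\leq c$.
\end{thm}

\begin{proof}
Let $S\subset(s_0,H(p))$ be a compact set of regular values, and let $f$ be continuous on $S$ with $0<f<\tau$. Choose $L$ and $J$ as in Proposition~\ref{prop:cross}. Fix $s_1$ with $s_0<s_1<\min S$, and put $\Omega=U_{s_1}$. Its closure lies in $U_{s_0}$. Let $u$ be the curve from Proposition~\ref{prop:small}, and let $Q$ be the component of $u(C)$ through $p$.

Fix $s\in S$. The closure of $U_s$ is a compact subset of $\Omega$. The set $Q$ is closed in $\Omega$ and noncompact, so it is not contained in $U_s$. It is connected and contains $p$, so it meets $\partial U_s$.

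Since $s$ is regular, $\partial U_s$ is a union of components of $H^{-1}(s)$. Therefore $u^{-1}(\partial U_s)$ is a nonempty relatively open subset of $(H\circ u)^{-1}(s)$. It is compact because $u$ is proper. Proposition~\ref{prop:cross} now gives $\int_Sf\leq c+\delta$.

Let $\delta\to0$ and apply \eqref{eq:sup} to get $\int_S\tau\leq c$. The regular values form an open set of full measure, so the theorem follows by exhausting them by compact sets.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:one} and \ref{thm:two}]
Let $H\geq0$ be a nonzero function as in the definition of $\chz(U)$. Extend it by zero to $\T$, and let $p$ be a maximum point. The set $U_0$ lies in a component of $U$, so it is thin, with the constant $c$ appearing in the relevant theorem. Since $\tau\geq1$, Theorem~\ref{th:period} gives $\max H\leq c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mink}]
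If the conclusion fails, then $U$ projects symplectomorphically onto a subset of $\T$ of rank $0$. This contradicts Theorem~\ref{thm:one}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:star}]
Abbondandolo--Bramham--Hryniewicz--Salom\~ao \cite{ABHS18} constructed tight contact forms on $S^3$ with minimal Reeb period $1$ and arbitrarily small volume. Every tight form on $S^3$ arises on the boundary of a star-shaped domain. After scaling, we obtain a star-shaped domain $X$ of volume less than $\epsilon$ whose boundary has minimal period $3$.

Let $F$ be the $2$-homogeneous function with $X=\{F\leq1\}$. The nonconstant closed orbits of $F$ have period at least $3$. The functions $\beta\circ F$, where $|\beta'|<3$ and $\beta$ is constant near $0$ and vanishes near $1$, show that $\chz(\operatorname{int}X)\geq3$. The image of an embedding of $X$ in a torus has rank $0$. By Theorem~\ref{thm:one}, that torus cannot have volume $1$.
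\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cot}]
Let $g$ be the genus of $\Sigma$. In the standard torus, with Darboux coordinates $(x,y)\in(\R^2/\Z^2)^2$, take the Lagrangian torus $\{y=0\}$ and $g-1$ distinct tori $\{x=\text{const}\}$. Each of the latter meets the first transversely in one point. Lagrangian surgery \cite{Pol91} at these points gives an embedded Lagrangian surface diffeomorphic to the connected sum of $g$ tori, that is, to $\Sigma$.

By Weinstein's theorem, the disk bundle of some radius $\rho>0$ embeds in the torus. Scaling the fibers by $\rho$ multiplies capacity by $\rho$, and takes $U$ to a subset of the torus of rank at most $3$. By Theorem~\ref{thm:two}, we may take $C=2/\rho$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:three}}

\begin{proof}
The proof has two steps.

\noindent\textbf{Step 1:} Let $p$ be a maximum point and $q$ a minimum point of $H$. Let $U_s$ be as above, and let $U'_s$ be the component of $\{H<s\}$ containing $q$. The rank of $U_s$ is nonincreasing in $s$, and that of $U'_s$ is nondecreasing.

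Let $s_+$ be the infimum of those $s<\max H$ for which $U_s$ has rank at most $3$, or $\max H$ if there are none. Let $s_-$ be the supremum of those $s>\min H$ for which $U'_s$ has rank at most $3$, or $\min H$ if there are none. Theorem~\ref{th:period}, applied to $H$ and to $-H$, gives
\[\int_{s_+}^{\max H}\tau\leq V+1,\qquad\int_{\min H}^{s_-}\tau\leq V+1.\]
It remains to show that $G$ does not meet $\{s:s_-<s<s_+\}$.

\noindent\textbf{Step 2:} Let $s$ be a regular value with $s_-<s<s_+$. Then $U_s$ and $U'_s$ both have rank $4$. A nonseparating component of $H^{-1}(s)$ would be dual to a nonzero class in $H^1(\T;\Q)$ that vanishes on $U_s$, which is impossible. So every component of $H^{-1}(s)$ separates $\T$.

Consequently, the graph whose vertices are the components of $\T\setminus H^{-1}(s)$, and whose edges are the components of $H^{-1}(s)$, is a tree. The sets $U_s$ and $U'_s$ are distinct vertices. An edge on the path between them is a hypersurface $Y$ that divides $\T$ into compact pieces $W_+\supset U_s$ and $W_-\supset U'_s$.

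Any $v\in H_1(\T;\Q)$ is the image of some $v_+\in H_1(W_+;\Q)$ and also of some $v_-\in H_1(W_-;\Q)$. By the Mayer--Vietoris sequence, $v_+$ and $v_-$ are the images of a single class in $H_1(Y;\Q)$. Hence $Y$ has rank $4$, and $s\notin G$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:small}}\label{sub:proof}

\subsubsection{Closed curves with point constraints}

We use the following standard consequence of the work of Gromov, Taubes and Li--Liu. Its derivation is recalled in Appendix~\ref{sec:app}.

\begin{prop}\label{prop:closed}
Let $W=\Sigma_g\times S^2$ carry a product symplectic form, where $\Sigma_g$ is a closed surface of genus $g$. Let $a,b\geq1$ be integers, and put
\[k=ab+b+a(1-g).\]
Assume $k\geq0$. For every tame almost-complex structure on $W$ and every set of at most $k$ points, there is a closed, connected, possibly nodal holomorphic curve through these points in the class $a[\Sigma_g]+b[S^2]$.
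\end{prop}

\subsubsection{Placing the lifts}

Choose an open set $\Omega'$ with $\overline\Omega\subset\Omega'$ and $\overline{\Omega'}\subset U$.

\begin{lem}\label{lem:lifts}
There are a manifold $W$ and integers $a,b$ as in Proposition~\ref{prop:closed}, an integer $N$ with $2\leq N\leq k$, and symplectic embeddings $\iota_1,\dots,\iota_N:\Omega'\to W$ with disjoint images, such that the class $a[\Sigma_g]+b[S^2]$ has area at most $N(c+\delta)$.
\end{lem}

\begin{proof}
Let $\Lambda'\subset\Lambda$ be a primitive sublattice that contains the image of $\pi_1(U)$. We take it of rank $1$ in case (a) and of rank $3$ in case (b). The set $U$ lifts to the cover $\R^4/\Lambda'$. Its lifts are pairwise disjoint, and $\Lambda/\Lambda'$ permutes them freely. Each of them contains a lift of $\Omega'$ with compact closure. We treat the two cases in turn.

\noindent\textbf{Case (a):} Complete a generator of $\Lambda'$ to a symplectic basis of $\R^4$. This identifies the cover with
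\[\big((\R/\Z\times\R)\times\R^2,\ d\theta\wedge dt+dx\wedge dy\big).\]
The deck group acts by translations. It projects isomorphically onto a lattice of covolume $V$ in $(t,x,y)$-space. The box
\[B_R=\big(\R/\Z\times(0,R^2)\big)\times(0,R)^2\]
therefore contains $N=(1+o(1))R^4/V$ lifts of $\Omega'$, as $R\to\infty$.

Each factor of $B_R$ is a planar surface of area $R^2$. Thus $B_R$ embeds in $W=S^2(R^2+1)\times S^2(R^2+1)$. Take $a=b=\lceil\sqrt N\rceil$. Then $k\geq N$, and the area of the class, divided by $N$, is
\[\frac{2\lceil\sqrt N\rceil(R^2+1)}{N}\longrightarrow2\sqrt V\qquad\text{as }R\to\infty.\]

\noindent\textbf{Case (b):} Since $\omega$ is integral, the kernel of its restriction to $\Lambda'\otimes\R$ is a rational line. Let $e_3$ be a primitive vector of $\Lambda'$ on this line. Extend it to a basis $e_1,e_2,e_3$ of $\Lambda'$, and then to a basis $e_1,\dots,e_4$ of $\Lambda$. We may choose signs so that $m=\omega(e_1,e_2)$ and $n=\omega(e_3,e_4)$ are positive. They are integers. The Pfaffian of $\omega$ in this basis is $mn$, so $mn=V$.

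Add a real combination of $e_1$ and $e_2$ to $e_4$ to obtain a vector $e_4'$ that is $\omega$-orthogonal to both. The coordinates $xe_1+ye_2+\theta e_3+te_4'$ identify the cover with
\[T^2(m)\times\big(\R/\Z\times\R,\ n\,d\theta\wedge dt\big).\]
The deck transformation $e_4$ increases $t$ by $1$. Choose $R$ so that one lift of $\Omega'$ lies in $\{|t|<R\}$. Then $N$ consecutive lifts lie in $\{-R<t<N+R\}$, and this region embeds in
\[W=T^2(m)\times S^2\big(n(N+2R+1)\big).\]
Take $a=N$ and $b=1$. Then $k=N+1$, and the area of the class, divided by $N$, is
\[\frac{mN+n(N+2R+1)}{N}\longrightarrow m+n\qquad\text{as }N\to\infty.\]
Finally, $m+n\leq mn+1=V+1$, because $(m-1)(n-1)\geq0$.
\end{proof}

\subsubsection{Completing the proof}

\begin{proof}[Proof of Proposition \ref{prop:small}]
Take the data from Lemma~\ref{lem:lifts}. Choose a compatible structure on $W$ that equals $(\iota_i)_*J$ on $\iota_i(\overline\Omega)$ for each $i$. By Proposition~\ref{prop:closed}, there is a closed connected curve $v$, of area at most $N(c+\delta)$, through the $N$ points $\iota_i(p)$. Let $\Gamma$ be its image.

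The sets $\iota_i(\Omega)$ are disjoint, and the area form of $v$ is nonnegative. So there is an $i$ for which the part of $v$ in $\iota_i(\Omega)$ has area at most $c+\delta$. Restrict the nonconstant components of $v$ to the preimage of $\iota_i(\Omega)$, and compose with $\iota_i^{-1}$. This gives a proper $J$-holomorphic map $u$ to $\Omega$ that passes through $p$ and satisfies (i).

The set $\Gamma$ is connected. It is also locally connected, being a continuous image of a compact surface. Hence the component of $\Gamma\cap\iota_i(\Omega)$ through $\iota_i(p)$ is open in $\Gamma$. If it were compact, it would be all of $\Gamma$. This is impossible, since $N\geq2$ and $\Gamma$ contains the other points $\iota_{i'}(p)$. This proves (ii).
\end{proof}

\subsection{Other $4$-manifolds}

The argument also applies to $\Sigma_g\times T^2$ with $g\geq1$ and a product form whose factors have areas $A_1$ and $A_2$. Suppose that $U$ is open and connected, and that its image in $H_1(T^2;\Q)$ has dimension at most $1$. Then $U$ lifts to a cover $\Sigma_g\times(\R/\Z\times\R)$. As in case (b), $N$ lifts of $\Omega'$ fit in $\Sigma_g\times S^2(A_2N+O(1))$. The choice $a=N$, $b=g$ gives $k=N+g$. The rest of the proof is unchanged, and gives $\chz(U)\leq A_1+gA_2$.

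\section{Products with a punctured torus}\label{sec:punct}

This section proves Theorem~\ref{thm:four}. The curves from Proposition~\ref{prop:small} might leave a large subset of $P(\epsilon,A)$ near the puncture, at little cost in area. We deal with this by choosing a complex structure for which the fiber over the puncture is a removable singularity.

We use two theorems of Bishop \cite{Bis64}; see also \cite{Chi89}. Both concern analytic curves, that is, closed analytic subsets of pure dimension one in a complex manifold.
\begin{enumerate}[(B1)]
\item A sequence of analytic curves through a fixed point, with uniformly bounded area, has a subsequence that converges locally to an analytic curve through that point. The area of the limit is at most the lower limit of the areas.
\item An analytic curve of finite area in the complement of a proper analytic subset has analytic closure.
\end{enumerate}
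Here area is measured with a Hermitian metric on the ambient manifold.

\subsection{Geometric setup}

Let $E=T^2(\epsilon)\times D(A)$. Write $\sigma$ for the area form of the torus and $o$ for the puncture, and let $F=\{o\}\times D(A)$. On the disk use the coordinates $r=\pi|z|^2$ and $\theta\in\R/\Z$. Choose a closed $1$-form $\alpha$ on the torus that vanishes near $o$ and has an irrational period. Put
\[\lambda=d\theta+\alpha,\qquad\omega_\alpha=\sigma+dr\wedge\lambda.\]

Let $\psi^t$ be the flow of the vector field $Y$ on the torus with $\sigma(Y,-)=\alpha$. It preserves both $\sigma$ and $\alpha$. The diffeomorphism $(w,z)\mapsto(\psi^r(w),z)$ therefore pulls the product form back to $\omega_\alpha$, and it is the identity near $F$. So we may identify $P(\epsilon,A)$ with $(E\setminus F,\omega_\alpha)$.

The function $H=r:E\to[0,A)$ is proper, and $X_H=\partial_\theta$. Thus $\tau=1$ on $(0,A)$. In the notation of \S\ref{sub:stretch}, we have $Z=\partial_r$, and $\xi$ projects isomorphically to the tangent bundle of the torus. Let $j$ be the lift to $\xi$ of a complex structure on the torus.

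Since $A>V+1$, we can choose $S=[r_0,r_1]\subset(0,A)$ and a constant $0<f<1$ with
\begin{equation}\label{eq:choice}
f\cdot(r_1-r_0)>V+1.
\end{equation}
Fix $L$ as in Proposition~\ref{prop:cross}. Let $\ell$ be a positive smooth function on $(0,A)$ that equals $L$ on $S$ and equals $1/(4\pi r)$ near $0$. Define $J$ on $\{r>0\}$ by \eqref{eq:JL}, with $\ell(r)$ in place of $L$.

\begin{lem}\label{lem:flat}
The structure $J$ extends to an integrable compatible structure on $E$, and $F$ is a complex curve. Every compact analytic curve in $E$ lies in $\{r=0\}$.
\end{lem}

\begin{proof}
The form $\ell(r)\,dr+i\lambda$ is closed and has type $(1,0)$. Let $\mu$ be a primitive of $\ell$ that equals $(\log r)/4\pi$ near $0$, and let $\phi$ be a local primitive of $\alpha$. Then
\[\zeta=\exp\big(2\pi(\mu(r)+i\theta+i\phi)\big)\]
and a holomorphic coordinate on the torus are local holomorphic coordinates. Near $r=0$ we have $\zeta=\sqrt\pi\,z\,e^{2\pi i\phi}$, so these coordinates extend smoothly. They exhibit $E$ as an open neighborhood of the zero section in a flat unitary line bundle. The extension is compatible with $\omega_\alpha$, and $F$ is a fiber. The holonomy of the bundle is infinite, because $\alpha$ has an irrational period.

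The function $|\zeta|^2$ is globally defined. It is subharmonic, hence constant, on each compact irreducible curve. Then $\zeta$ is locally constant along the curve, so the curve is a leaf of the flat connection. The only compact leaf is the zero section.
\end{proof}

\subsection{Proof of Theorem \ref{thm:four}}

\begin{proof}
Exhaust $E\setminus F$ by open sets $\Omega_n$, each the product of a one-holed torus and a disk, with $\overline{\Omega_n}$ a compact subset of $\Omega_{n+1}$. Suppose that every $\Omega_n$ embeds in an integral torus of volume $V$. Fix a point $p\in\Omega_1$ with $0<r(p)<r_0$, after shrinking the hole and enlarging the disk if necessary. The proof has two steps.

\noindent\textbf{Step 1:} We construct a curve of small area in $E$. The group $H_1(\Omega_{n+1};\Q)$ has dimension $2$, so the image of $\Omega_{n+1}$ in the torus is thin with constant $V+1$. Transport $J$ from $\overline{\Omega_n}$ to the torus and extend it compatibly. Proposition~\ref{prop:small} gives a proper holomorphic map to $\Omega_n$, through $p$, of area at most $V+1+1/n$. Its image is an analytic curve in $\Omega_n$.

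By (B1) and a diagonal argument, there is an analytic curve in $E\setminus F$ through $p$, of area at most $V+1$. By (B2), its closure in $E$ is analytic. Let $\Gamma$ be an irreducible component of this closure that contains $p$. Its area is at most $V+1$.

\noindent\textbf{Step 2:} Since $r(p)>0$, Lemma~\ref{lem:flat} shows that $\Gamma$ is not compact. It is closed and connected, and $r$ is proper. So $r$ takes every value in $S$ on $\Gamma$. The normalization $u:C\to\Gamma\subset E$ is a proper holomorphic map, and therefore $(r\circ u)^{-1}(s)$ is compact and nonempty for each $s\in S$.

By Proposition~\ref{prop:cross}, the area of $\Gamma$ is at least $f\cdot(r_1-r_0)$. This contradicts \eqref{eq:choice} and Step 1.
\end{proof}

\appendix

\section{Existence of closed curves}\label{sec:app}

We recall how Proposition~\ref{prop:closed} follows from published results. Put $B=a[\Sigma_g]+b[S^2]$. Then
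\[B\cdot B=2ab,\qquad c_1(B)=a(2-2g)+2b,\qquad k=\tfrac12\big(B\cdot B+c_1(B)\big).\]
The number $k$ is the number of point constraints in Taubes' Gromov invariant $\operatorname{Gr}(B)$ \cite{Tau96}.

Let $\kappa$ be the canonical class. The class $\kappa-B$ has negative intersection with the fiber $[S^2]$, so its Gromov invariant vanishes. The wall-crossing formula \cite{LL95} and the equality of Seiberg--Witten and Gromov invariants \cite{LL99} then give
\[|\operatorname{Gr}(B)|=(B\cdot[S^2]+1)^g=(a+1)^g\neq0.\]
See also \cite[\S2]{McD98}. Thus, for a generic tame structure and $k$ generic points, $B$ is represented by a union of disjoint embedded holomorphic curves, with multiplicities, that passes through the points.

The intersection form of $W$ is even, so $W$ contains no exceptional spheres. Each component therefore has nonnegative self-intersection, and it has positive area. The intersection form has signature $(1,1)$. If there were several components, their classes would be pairwise orthogonal, hence proportional and of square zero. This would give $B\cdot B=0$, which is false. Multiplicities greater than one occur only for tori of square zero. So $B$ is represented by one connected embedded curve, whose genus is fixed by the adjunction formula.

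An arbitrary tame structure and set of points are a limit of generic ones, after adding points if there are fewer than $k$. Gromov compactness \cite{Gro85} gives a connected nodal curve in the limit. The same deduction is carried out for general classes in \cite[Appendix A]{Pra24}.

\end{document}
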